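\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Fermi isospectrality for centrosymmetric potentials]{Fermi isospectrality for centrosymmetric periodic Schr\"odinger operators on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ and $Y$ be smooth, real, even potentials on $\R^3$ with a common period lattice. Assume that $-\Delta+V$ and $-\Delta+Y$ have the same Fermi variety at a single energy. We prove:
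\begin{enumerate}
\item for every lattice, if $V$ is neither separable nor a finite sum of one-dimensional potentials, then $Y$ is a translate of $V$;
\item for almost every lattice, $Y$ is a translate of $V$ whenever $V$ is not one-dimensional;
\item outside an explicit class of finite sums of one-dimensional potentials, $Y$ arises from $V$ by a translation and isospectral changes of the separated one-dimensional summands. In particular, one Fermi variety determines all the others.
\end{enumerate}
The potentials are not assumed to be small, analytic or generic.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Gamma\subset\R^3$ be a lattice and $\Lambda=\{\xi:\xi\cdot\Gamma\subset2\pi\Z\}$. By a \emph{potential} we mean a smooth real $\Gamma$-periodic function $V(x)=\sum_{\xi\in\Lambda}\hat V(\xi)e^{i\xi\cdot x}$. Its average is $[V]=\hat V(0)$. A potential with a center of symmetry becomes even after a translation. Consider the problem
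\begin{equation}\label{bloch}
-\Delta f+Vf=\lambda f,\qquad f(x+\gamma)=e^{ik\cdot\gamma}f(x)\quad(\gamma\in\Gamma).
\end{equation}

\begin{definition}
The \emph{Fermi variety} $F_\lambda(V)$ is the set of $k\in\C^3$ for which \eqref{bloch} has a nonzero solution. Two potentials are \emph{Fermi isospectral} if $F_\lambda(V)=F_\lambda(Y)$ for one $\lambda\in\C$. They are \emph{Floquet isospectral} if \eqref{bloch} has the same eigenvalues for both, with multiplicities, for all real $k$.
\end{definition}

A Hill operator has a torus of isospectral potentials, and separable potentials inherit these tori. Since the work of Eskin, Ralston and Trubowitz \cite{ERT1,ERT2}, the central question has been whether there is any other non-uniqueness; see \cite[Section 5]{Ku}. We consider it together with its one-energy form.
\begin{enumerate}
\item[Q1.] Does the Floquet spectrum determine a non-separable potential up to $x\mapsto\pm x+x_0$?
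\item[Q2.] Does a single Fermi variety suffice?
\end{enumerate}
B\"attig, Kn\"orrer and Trubowitz \cite{BKT} on $\R^3$, and Liu \cite{Liu} on $\Z^d$ with $d\ge3$, showed that one Fermi variety recognizes separable potentials and the zero potential. Those theorems do not identify a non-separable potential. We answer Q1 and Q2 within the class of centrosymmetric potentials on $\R^3$, apart from an explicit family that is empty for almost every lattice.

For a line $\ell$ spanned by a vector of $\Lambda$, put
\[
V_\ell(x)=\sum_{\xi\in\ell\cap\Lambda\setminus\{0\}}\hat V(\xi)e^{i\xi\cdot x},\qquad \D(V)=\{\ell:V_\ell\ne0\}.
\]
Each $V_\ell$ is a Hill potential in the coordinate along $\ell$. Call $\ell\in\D(V)$ \emph{isolated} if it is orthogonal to all other lines of $\D(V)$, and call $V$ \emph{separable} if it has an isolated line. Let $\D_0(V)$ be the set of non-isolated lines. Then
\[
V=[V]+V_0+\sum_{\ell\ \mathrm{isolated}}V_\ell,\qquad V_0=\sum_{\ell\in\D_0(V)}V_\ell .
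\]
We write $R_v$ for the reflection in the plane orthogonal to a vector or line $v$.

\begin{definition}
$V$ is \emph{exceptional} if $\D_0(V)$ is finite, and either contains two orthogonal lines or is invariant under $R_\ell$ for some $\ell\in\D_0(V)$.
\end{definition}

\begin{theorem}\label{main}
Let $V$ and $Y$ be even potentials, with $V$ not exceptional, and let $\lambda\in\C$. Then $F_\lambda(V)=F_\lambda(Y)$ if and only if
\begin{enumerate}
\item $[V]=[Y]$ and $\D(V)=\D(Y)$;
\item $Y_0=V_0(\cdot+x_0)$ for some $x_0\in\R^3$;
\item the Hill potentials $V_\ell$ and $Y_\ell$ are isospectral for each isolated line $\ell$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} has the following consequences.

\begin{theorem}\label{main2}
Let $V$ and $Y$ be even and Fermi isospectral. If $V$ is neither separable nor a finite sum of one-dimensional potentials, then $Y$ is a translate of $V$.
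\end{theorem}

\begin{theorem}\label{main3}
Assume that no two nonzero vectors of $\Lambda$ are orthogonal. Let $V$ and $Y$ be even and Fermi isospectral. If $V$ is not a function of a single linear form, then $Y$ is a translate of $V$.
\end{theorem}

The hypothesis on $\Lambda$ holds for almost every lattice. It says that $|\xi|=|\eta|$ only for $\xi=\pm\eta$, which is the length condition of \cite{ERT1} imposed on the dual lattice.

\begin{corollary}\label{cor}
Let $V$ and $Y$ be even, with $V$ not exceptional. If they are Fermi isospectral, then they are Floquet isospectral, and $F_\lambda(V)=F_\lambda(Y)$ for every $\lambda$.
\end{corollary}

\begin{remark}
Both potentials are assumed even. We do not settle Q1 and Q2 for potentials without a center of symmetry, for exceptional potentials, or in dimensions above three.
\end{remark}

\begin{remark}
The closest earlier results are the following.
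\begin{enumerate}
\item[(a)] One Fermi variety determines the spectra of all the $V_\ell$ \cite{BKT}. For even potentials this leaves one unknown sign for each open gap of each $V_\ell$. Our task is to determine these signs.
\item[(b)] Using all energies, rigidity was proved for special classes of planar analytic potentials in \cite{ERT2,Wa}, and for deformations of generic even analytic electromagnetic potentials in \cite{Es}. Veliev \cite{Ve} reconstructs a special class of potentials on $\R^3$ from all the band functions.
\item[(c)] Floquet isospectrality of separable potentials is studied in \cite{ERT1,GK}.
\item[(d)] On $\Z^2$, one Fermi variety does not even determine the zero potential \cite{BFL}.
\end{enumerate}
\end{remark}

We now describe the proof. For large $a\in\Lambda$, two sheets of the free Fermi variety cross along a conic. Near the conic, $F_\lambda(V)$ has an equation $AB=g^2$, and we call $a$ \emph{open} if $g$ does not vanish identically on the curve $A=B=0$. The coupling $g$ is smaller than any power of $|a|^{-1}$, and we never bound it from below. We use only that the couplings of two even Fermi isospectral potentials agree up to a sign $s(a)$ and a known factor. By continuing the curve around a branch point of the Hill curve of $V_\ell$, we obtain
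\[
s(a-e)=s(a)s(e),
\]
where $e$ labels an open gap of $V_\ell$ and $s(e)$ is the unknown sign in (a). Closing up a chain of such steps shows that the unknown signs form a character, and a character is a translation.

The picture of free sheets joined by handles comes from \cite{Kr,KT,FKT}, and the method of separating resonant clusters from work such as \cite{Bo}. Analytic continuation is combined with lattice shifts of the quasimomentum, for a different purpose, in \cite{Liu2}. Lemma \ref{polygon} uses a locus equation of the kind in \cite{CFV} and a convexity argument in the spirit of \cite{KoT}; compare also \cite{FKT2}.

Section \ref{S2} collects standard material. Section \ref{S3} describes the Fermi variety of one potential near the conics, and Section \ref{S4} compares two Fermi isospectral potentials. Theorem \ref{main} is proved in Section \ref{S5}, and its consequences in Section \ref{S6}.

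\section{Basics}\label{S2}

All potentials below are even, and $\lambda$ is fixed. Dot products and squares of complex vectors are bilinear. In the Fourier basis $\{\one_\xi\}$, problem \eqref{bloch} is given by the matrix
\[
H(\xi,\eta)=l_\xi\,\delta_{\xi\eta}+\hat V(\xi-\eta),\qquad l_\xi=(k+\xi)^2-\lambda .
\]
Since $V$ is even, $H$ is \emph{symmetric} for all complex $k$. Let $H_X$ be its restriction to $X\subset\Lambda$. Fix a constant $M$ that is large compared with $1+(\sum|\hat V|+\sum|\hat Y|)^2$.

\begin{lemma}\label{loc}
Let $S\subset X$ and $|l_\xi|\ge M$ on $X\setminus S$. Then for all $r\ge 1$ and $N$,
\[
\|f\|_{\ell^2(\{\dist(\cdot,S)\ge r\})}\le C\|H_Xf\|_{\ell^2(X\setminus S)}+C_Nr^{-N}\|f\| .
\]
\end{lemma}
\begin{proof}
Solve for $f$ on $X\setminus S$ by a Neumann series. A path of $n$ steps that leaves $S$ and reaches distance $r$ contains a step of length at least $r/n$. Since $\hat V$ decays rapidly, these paths contribute at most $C_N2^{-n}(n/r)^N\|f\|$. Now sum over $n$.
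\end{proof}

Let $P=\{0,a\}$; we call its points the \emph{pivots}. If $H_{\Lambda\setminus P}$ is invertible, there are unique vectors $\varphi,\psi$ with $(\varphi_0,\varphi_a)=(1,0)$ and $(\psi_0,\psi_a)=(0,1)$ such that
\begin{equation}\label{schur}
H\varphi=A\one_0+g\one_a,\qquad H\psi=g\one_0+B\one_a
\end{equation}
for some scalars $A,B,g$. In that case $k\in F_\lambda(V)$ if and only if $AB=g^2$. By symmetry of $H$, we have $dA=\sum\varphi_\xi^2\,dl_\xi$ and $dB=\sum\psi_\xi^2\,dl_\xi$.

Let $\ell=\R u$ with $|u|=1$ and $\ell\cap\Lambda=\Z pu$, $p>0$. Let $h(z)$ be the operator on $\ell^2(\ell\cap\Lambda)$ with matrix $(z+u\cdot\xi)^2\delta_{\xi\eta}+\hat V_\ell(\xi-\eta)$. We call $e=\pm npu$ a \emph{gap vector} if the $n$th gap of the Hill potential $V_\ell$ is open. We use the following classical facts.

\begin{enumerate}
\item[(H1)] \cite{MO} There is an even function $E(z)$, holomorphic off a family of vertical slits. There is one slit for each gap vector $e$, with endpoints $\frac12u\cdot e\pm ih_e$. We call these endpoints \emph{tips}. Here $h_e=h_{-e}>0$ and $h_e\to0$ as $|e|\to\infty$. We have $E(z)=z^2+o(1)$ as $|\im z|\to\infty$. For $\re z\notin\frac p2\Z$ the eigenvalues of $h(z)$ are simple and equal to $E(z+u\cdot\xi)$, $\xi\in\ell\cap\Lambda$; the corresponding eigenvector tends to $\one_\xi$ as $\im z\to\infty$. For real $|z|<p/2$, the lowest eigenvalue is $E(z)$. The function $E$ continues across the slits except at the tips, and a circuit around a tip $\omega$ turns $E(z)$ into $E(z-2\re\omega)$.
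\item[(H2)] \cite{MW} The kernel of $h(z)-E$ is two-dimensional only if $E$ is a closed gap. The $n$th gap lies within $\|V_\ell\|_\infty$ of $(np/2)^2$.
\item[(H3)] \cite{Bg,Ho} The frequencies of $V_\ell$ lie in the group generated by the gap vectors on $\ell$. In particular, $V_\ell\neq0$ if and only if it has an open gap.
\item[(H4)] \cite{Bg,MW,PT} The eigenfunctions at the two edges of an open gap have opposite parities. Let $\varepsilon_V(e)=\pm1$ be the parity at the lower edge. The edge with the odd eigenfunction is a Dirichlet eigenvalue, and an even potential is determined by its Dirichlet spectrum. Thus $V_\ell$ is determined by its gaps and the signs $\varepsilon_V(e)$.
\item[(H5)] \cite{IM} A nonconstant potential with finitely many open gaps is meromorphic on $\C$ and has poles. Its principal parts have the form $m(t-t_0)^{-2}$ with $m>0$.
\end{enumerate}

The next lemma is due to \cite{BKT}. We include a short proof.

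\begin{lemma}\label{dir}
If $F_\lambda(V)=F_\lambda(Y)$, then $[V]=[Y]$, and $V_\ell$ and $Y_\ell$ are isospectral for every $\ell$. In particular, $\D(V)=\D(Y)$.
\end{lemma}
\begin{proof}
Fix $z\in\R$ and $\zeta\perp u$ with $\zeta^2=0$ and $\zeta\cdot\bar\zeta=\frac12$. For $E$ in a fixed disc and $\tau\le|\kappa|\le2\tau$, put $k=zu+\kappa\zeta+(\lambda-E)\bar\zeta/\kappa$. Then
\[
l_\xi=2\kappa\zeta\cdot\xi+\xi^2+2zu\cdot\xi+O(1+|\xi|/\tau).
\]
Let $\xi'\neq0$ be the projection of $\xi$ to $u^\perp$. The inequality $|l_\xi|\le\tau^{1/4}$, for some $E$ in the disc, requires $\xi^2\le C\tau|\xi'|$ and confines $\kappa$ to a disc of radius $C\tau^{1/4}/|\xi'|$. These discs have total area at most
\[
C\tau^{1/2}\sum_{0<|\xi'|\le C\tau}(\tau|\xi'|)^{1/2}|\xi'|^{-2}\le C\tau^{3/2}.
\]
So we may let $\kappa\to\infty$ outside them. The Schur complement of $H$ on $\ell\cap\Lambda$ is then $h(z)+[V]-E+O(\tau^{-1/4})$. By the operator Rouch\'e theorem, the values of $E$ with $k\in F_\lambda(V)$ converge to the spectrum of $h(z)+[V]$. Hence $F_\lambda(V)$ determines $E(z)+[V]$, and (H1) and (H3) finish the proof.
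\end{proof}

From now on we shift $\lambda$ so that $[V]=[Y]=0$.

\section{Technical preparations, I}\label{S3}

Let $a\in\Lambda$ be large, and choose $\zeta\perp a$ with $\zeta^2=0$ and $\zeta\cdot\bar\zeta=\frac12$. Near the conic $l_0=l_a=0$ we use the coordinates $\alpha=l_0$, $\beta=l_a$ and $w\in\C/2\pi i|a|\Z$, where
\begin{equation}\label{coord}
k=\frac{k\cdot a}{a^2}\,a+\nu\big(e^{w/|a|}\zeta+e^{-w/|a|}\bar\zeta\big),\quad
k\cdot a=\frac{\beta-\alpha-a^2}{2},\quad \nu^2=\lambda+\alpha-\frac{(k\cdot a)^2}{a^2},
\end{equation}
and $\nu$ is close to $i|a|/2$. Put
\[
\tau=|a|e^{|\re w|/|a|},\qquad d(\xi)=\frac{|\xi||\xi-a|}{|a|}\ge\tfrac12\dist(\xi,P).
\]
For bounded $\alpha,\beta$ we have $k^2=O(1)$ and $|k|\asymp|\im k|\asymp\tau$. Below, $K$ is a fixed constant and $|a|$ is large in terms of $K$. Constants may depend on $K$ but not on $a$ or $w$. The symbol $o(1)$ refers to $|a|\to\infty$, and $O(\tau^{-\infty})$ means $O(\tau^{-N})$ for every $N$.

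\begin{lemma}\label{geom}
Let $|\alpha|,|\beta|\le K$ and $\xi\notin P$.
\begin{enumerate}
\item If $|l_\xi|\le Kd(\xi)$, then $|\partial_wl_\xi|=(1+o(1))d(\xi)$.
\item $|\partial_\alpha l_\xi-1|+|\partial_\beta l_\xi|\le C(|\xi|+d(\xi))/|a|+C|l_\xi|/a^2$. The same holds with $\alpha,\beta$ interchanged and $|\xi|$ replaced by $|\xi-a|$.
\item For $1\le m\le\tau^{1/2}$, the points $\eta\in\Lambda$ with $|l_\eta|\le m$ in a ball of radius $\tau^{1/4}$ are collinear, and there are at most $C\sqrt m$ of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $d=d(\xi)$ and note that $|\xi|\le2|a|+d$.

(1) We have $\partial_wk=\pm i\,a\times k/a^2$. So $(\partial_wl_\xi)^2=-4J/a^4$, where $J$ is the Gram determinant
\[
J=k^2|a\times\xi|^2-a^2(k\cdot\xi)^2-\xi^2(k\cdot a)^2+2(k\cdot a)(k\cdot\xi)(a\cdot\xi).
\]
At $(k^2,k\cdot a,k\cdot\xi)=(0,-a^2/2,-\xi^2/2)$ we get $J=-a^4d^2/4$. The three partial derivatives there are $|a\times\xi|^2\le a^2d^2$, $\xi^2\,a\cdot(a-\xi)$ and $a^2\,\xi\cdot(\xi-a)$. The actual arguments differ from these by $O(1)$, $O(1)$ and $O(d)$. This changes $J$ by $o(a^4d^2)$.

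(2) By \eqref{coord}, $l_\xi=c_0+c_1$, where $c_0=\alpha+\xi^2+2(k\cdot a)(a\cdot\xi)/a^2=O(|a|d)$ and $c_1/\nu$ depends only on $w$. Differentiate, using $\partial_{\alpha,\beta}\log\nu=O(a^{-2})$.

(3) Suppose $\eta,\eta+b,\eta+b'$ are three such points with $b,b'$ independent. Then $(k+\eta)\cdot b$ and $(k+\eta)\cdot b'$ are $O(\tau^{1/2})$, and $|b\times b'|\ge c$. So the projection of $k+\eta$ to the plane of $b,b'$ is $O(\tau^{3/4})$. Since $(k+\eta)^2=O(\tau^{1/2})$, we get $|k+\eta|=O(\tau^{3/4})$, contradicting $|\im k|\asymp\tau$. On a line, $l_\eta$ is a monic quadratic polynomial in arclength, which gives the count.
\end{proof}

A holomorphic function of almost constant modulus is almost constant on a smaller disc. So (1) says that $l_\xi$ is almost affine in $w$, with slope of modulus $d(\xi)$, on any disc of bounded radius containing a point where $|l_\xi|\le Kd(\xi)$.

Let $\tau^{1/10}\le\rho\le2\tau^{1/10}$ and $\N=\{\xi\in\Lambda:\dist(\xi,P)\le\rho\}$. Define $A^\circ,B^\circ,g^\circ,\varphi^\circ,\psi^\circ$ as in \eqref{schur}, with $H_\N$ in place of $H$. Put $r_a=|a|^{-1/20}$.

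\begin{definition}
A \emph{$K$-chart} is a polydisc $|\alpha-\alpha_0|,|\beta-\beta_0|<r$, $|w-w_0|<r_a$, with a fixed value of $\rho$, with $1/K\le r\le1$ and $|\alpha_0|,|\beta_0|\le K$, on which the following hold.
\begin{enumerate}
\item[(C1)] $|l_\xi|\ge M$ for all $\xi\in\N$ with $\dist(\xi,P)>K$.
\item[(C2)] $\|H_{\N\setminus P}^{-1}\|\le K$.
\item[(C3)] For each $w$, the system $A^\circ=B^\circ=0$ has a unique solution $(\alpha,\beta)$. It lies in the bidisc of half the radius, and the inverse Jacobian there has norm at most $K$.
\end{enumerate}
We denote the corresponding point $k$ by $\Sigma^\circ(w)$.
\end{definition}

On a chart, $A^\circ,B^\circ,g^\circ$ are bounded. By Lemma \ref{loc}, the vectors $\varphi^\circ,\psi^\circ$ decay rapidly away from $P$. Hence another choice of $\rho$ changes these objects only by $O(\tau^{-\infty})$.

\begin{lemma}\label{far}
For each $K$ there is $N$ with the following property. Every $K$-chart has a connected open set $G\subset\{|w-w_0|<r_a/2\}$, omitting only measure $O(1/\tau)$ of this disc, such that for $w\in G$, on the polydisc of radius $\sigma=\tau^{-N}$ about $\Sigma^\circ(w)$, the operator $H_{\Lambda\setminus P}$ is invertible and
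\[
(A,B,g,\varphi,\psi)=(A^\circ,B^\circ,g^\circ,\varphi^\circ,\psi^\circ)+O(\tau^{-\infty}).
\]
If \textup{(C1)} and \textup{(C2)} also hold for $Y$, then $G$ can be chosen to serve both potentials.
\end{lemma}
\begin{proof}
We first work on the curve $\Sigma^\circ$. Let $m_0$ be the bound in Lemma \ref{geom}(3) for $m=M$, and put $\rho_1=\rho/(10m_0)$. Split $\{\xi\notin\N:|l_\xi|<M\}$ into clusters by linking points at distance at most $\rho_1$. A cluster has at most $m_0$ points and diameter at most $\rho/10$, and it lies in $|\xi|\le C\tau$. Call its $\rho_1/3$-neighborhood a \emph{block}. As $w$ varies, at most $\tau^C$ different blocks occur.

\emph{Step 1: one block.} On a block $X$, all the numbers $d(\eta)$ are comparable to one number $d$, with $c\rho\le d\le C\tau^2$. By Cauchy's estimate, $\alpha$ and $\beta$ have derivatives $O(1/r_a)$ along $\Sigma^\circ$, and $1/r_a=o(\min(\rho,|a|))$. So Lemma \ref{geom}(1),(2) give $|dl_\eta/dw|=(1+o(1))d(\eta)$ along $\Sigma^\circ$ wherever $l_\eta$ is bounded.

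Cover $\{|w-w_0|\le r_a/2\}$ by at most $\tau^C$ discs of radius $1/d$. Enlarge one of them to a disc $D$ of radius $R/d$, where $R$ is a large constant. Let $X'$ be the set of $\eta\in X$ with $|l_\eta|<M$ somewhere on $D$. For these $\eta$, the function $l_\eta$ is almost affine and bounded by $M+CR$ on $D$. Hence $|X'|\le C\sqrt{M+R}$. The part of $D$ where some $|l_\eta|<M$ has area at most $C\sqrt{M+R}\,M^2/d^2$. For large $R$, there is therefore a point in the central tenth of $D$ at which all $|l_\eta|\ge M$, so that $H_X^{-1}$ is bounded there.

The Schur complement of $H_X$ on $X'$ is a bounded holomorphic matrix of bounded size on $D$, and its determinant is bounded below at that point. By Jensen's formula, the determinant has boundedly many zeros in the central half of $D$. By Harnack's inequality, it is at least $c\,\tau^{-CN_0}$ on the original disc outside the $\tau^{-N_0}$-neighborhoods of these zeros. There $\|H_X^{-1}\|\le\tau^{C'N_0}$.

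Choose $N_0$ so that the removed discs, over all blocks and for both potentials, have total radius at most $1/\tau$. The concentric circles and the radii that avoid them lie in one component of what remains. Let $G$ be that component.

\emph{Step 2: all blocks.} Let $w\in G$, and let $f$ be in the domain of $H_{\Lambda\setminus P}$. Apply Lemma \ref{loc}, with $S$ consisting of the clusters and the points within $K$ of $P$. At distance $\ge\rho_1/6$ from $S$, the norm of $f$ is at most $C\|H_{\Lambda\setminus P}f\|+O(\tau^{-\infty})\|f\|$. Cut $f$ off to each block, and to the $\rho/2$-neighborhood of $P$. The errors made by these cutoffs obey the same bound, because $\hat V$ decays rapidly. Step 1 and (C2) now give
\[
\|f\|\le\tau^C\|H_{\Lambda\setminus P}f\|+O(\tau^{-\infty})\|f\| .
\]
The operator is Fredholm of index zero, so $\|H_{\Lambda\setminus P}^{-1}\|\le2\tau^C$. For large $N$, a bound of this form persists on the $\sigma$-polydisc. Finally, $\varphi^\circ$ and $\psi^\circ$, extended by zero, satisfy the equations for $\varphi$ and $\psi$ up to $O(\tau^{-\infty})$.
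\end{proof}

For $w\in G$, the exact system $A=B=0$ therefore has a unique solution $\Sigma(w)$ near $\Sigma^\circ(w)$, and $g(\Sigma(w))$ is holomorphic on $G$. Call the chart \emph{open} if this function is not identically zero. Suppose that two charts describe the same branch of $\Sigma^\circ$ over a common $w$-disc of radius $cr_a$ inside both half-discs. Then their sets $G$ intersect. Hence \emph{openness propagates along chains of overlapping charts}.

Next we construct a standard family of charts. If $\tau\ge|a|^5$ and $0<\dist(\xi,P)\le4\tau^{1/10}$, then \eqref{coord} and the bound $\dist(\xi,\R a)\ge c/|a|$ for $\xi\notin\R a$ give
\begin{equation}\label{end}
|l_\xi|\ge c|a|\quad(\xi\in\R a),\qquad |l_\xi|\ge c\tau/|a|\quad(\xi\notin\R a).
\end{equation}
Set $\alpha=\beta=0$. For each zero $w$ of some $l_\xi$ with $0<\dist(\xi,P)\le4\tau(w)^{1/10}$, remove from the $w$-cylinder the closed disc about $w$ of radius $C_1/d(\xi)+2r_a$. Here $C_1$ is a large constant.

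\begin{lemma}\label{omega}
The components of the union of the removed discs have bounded diameter. Let $\Omega_a$ be the component of the complement that contains both ends of the cylinder. For $w_0\in\Omega_a$, the polydisc with $\alpha_0=\beta_0=0$ and $r=1$ is a $K_0$-chart, where $K_0$ is independent of $a$.
\end{lemma}
\begin{proof}
By \eqref{end}, the zeros have $\tau<|a|^5$. So each $\xi$ is attached to one pivot, and $d(\xi)=(1+o(1))\dist(\xi,P)$. Consider two zeros at bounded distance that belong to distinct points $\xi,\xi'$ attached to $0$. By Lemma \ref{geom}(1),(3), the points $0,\xi,\xi'$ are collinear. Then $|l_{\xi'}|=|\xi'||\xi'-\xi|$ at the zero of $l_\xi$, so the two zeros are at least $c$ apart. The same holds for the pivot $a$.

Thus a disc of any fixed radius meets boundedly many removed discs of radius greater than $c/9$, with a bound independent of that fixed radius. A connected union of the smaller discs contains at most one disc for each pivot. This proves the first claim.

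On the stated polydisc, Lemma \ref{geom}(1),(2) and \eqref{end} give $|l_\xi|\ge M$ for all $\xi\in\N\setminus P$. Hence (C1) and (C2) hold, and $A^\circ=\alpha+O(1/M)$, $B^\circ=\beta+O(1/M)$. This gives (C3).
\end{proof}

We call a large vector $a$ \emph{open} if one, and hence each, of the charts in Lemma \ref{omega} is open. By the symmetry between the pivots, $a$ is open if and only if $-a$ is.

\begin{lemma}\label{source}
Let $|a|$ be large.
\begin{enumerate}
\item If $a$ is a gap vector, then $a$ is open.
\item If $\R a\notin\D(V)$ and
\[
Q(a):=\sum_{b\notin\R a}\hat V(b)\hat V(a-b)\frac{b\cdot(a-b)}{(\zeta\cdot b)^2}\ne0,
\]
then $a$ is open.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $a$ and let $\re w\to+\infty$ through the sets $G$. Put $\kappa=\nu e^{w/|a|}$, and eliminate from $H_\N$ the points off $\ell=\R a$. By \eqref{end}, what remains is a truncation of $h(z)-E+W$. Here $z=k\cdot a/|a|$, $E=z^2-\alpha$ and $\|W\|=O(1/|\kappa|)$.

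(1) If $a$ is not open, then $A=B=g=0$ on $\Sigma$. In the limit we find $z$ and $E=a^2/4+O(1)$ for which the Schur complement of $h(z)-E$ on $P$ vanishes. The kernel of $h(z)-E$ is then two-dimensional. By (H2), the gap labelled by $a$ is closed.

(2) Now $h(z)$ is diagonal, and $l_b=2\kappa\zeta\cdot b+O(1+b^2)$. The term of order $\kappa^{-1}$ in $W(\xi,\eta)$ cancels under $b\mapsto\xi+\eta-b$. So the columns $W\one_0$ and $W\one_a$ are $O(\kappa^{-2})$. It follows that on $\Sigma$ we have $\alpha,\beta=O(\kappa^{-2})$ and
\[
g=-\sum_b\frac{\hat V(b)\hat V(a-b)}{l_b}+\sum_{b_1+b_2+b_3=a}\frac{\hat V(b_1)\hat V(b_2)\hat V(b_3)}{l_{b_1}l_{b_1+b_2}}+O(\kappa^{-3}),
\]
where the sums are restricted to denominators indexed by $\N\setminus\ell$. Since $l_b+l_{a-b}=\alpha+\beta-2b\cdot(a-b)$, the first term is $-Q(a)/(4\kappa^2)+o(\kappa^{-2})$. In the second sum, put $x_i=\zeta\cdot b_i$. These numbers are nonzero and add up to $0$. The leading coefficient $-1/(4x_1x_3)$ therefore vanishes on symmetrization. Hence $\kappa^2g\to-Q(a)/4\neq0$.
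\end{proof}

\begin{lemma}\label{polygon}
Suppose that $\D_0(V)$ is finite and nonempty, contains no orthogonal pair, and that each of its lines carries finitely many gap vectors. Then $Q(a)\ne0$ for vectors $a$ on infinitely many different lines in the span of $\D_0(V)$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the plane spanned by two lines of $\D_0(V)$. Let $\R u_j$, with $|u_j|=1$, be the lines of $\D(V)$ in $\Pi$; they all belong to $\D_0(V)$. Write $V_{\R u_j}(x)=U_j'(u_j\cdot x)$ with $U_j$ periodic of mean zero. On $\Pi$ define
\[
\Phi(x)=\sum_{i<j}c_{ij}U_i(u_i\cdot x)U_j(u_j\cdot x),\qquad c_{ij}=\frac{u_i\cdot u_j}{|u_i\times u_j|^2}.
\]
For $a\in\Pi\cap\Lambda$ outside finitely many lines, only $b\in\Pi$ contribute to $Q(a)$. For such $b$, the number $(\zeta\cdot b)^2$ is a fixed nonzero multiple of $|b\times(a-b)|^2$. So $Q(a)$ is a nonzero multiple of $\hat\Phi(a)$. If the lemma fails, then $\Phi$ is a finite sum of functions $\Phi_m$, each depending on one linear form.

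By (H5), $U_j$ is meromorphic with simple poles of negative residue, for either orientation of $u_j$. Let $\eta_j>0$ be the distance from its poles to $\R$. Then $\Phi$ is holomorphic on the tube over the centrally symmetric polygon $\{y\in\Pi:|u_j\cdot y|<\eta_j\ \text{for all }j\}$. So is each $\Phi_m$, being a part of the Fourier series of $\Phi$. The polygon has at least four vertices, and no two $u_j$ are orthogonal. Hence it has two adjacent sides whose outward normals, say $u_1$ and $u_2$, form an angle $\theta<\pi/2$.

Choose poles $t_i$ of $U_i$ with $\im t_i=\eta_i$, for $i=1,2$. Choose a unit vector $n\in\Pi$ with $n\perp u_1$ and $n\cdot u_2>0$, and put $\Psi=\sum_{j\ne1}c_{1j}U_j(u_j\cdot x)$. Near a point lying over the interior of the first side, every $\partial_n\Phi_m$ and every $U_j$ with $j\neq1$ is holomorphic. Therefore so is $U_1\partial_n\Psi$. It follows that $\Psi$ is constant on the complex line $u_1\cdot x=t_1$.

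Consider the point of this line where $u_2\cdot x=t_2$. It lies over the common vertex of the two sides. If $U_j$ has a pole there, then after a choice of orientation $u_j$ is an outward normal at this vertex. For $j\ne1$ it makes an angle $\theta_j\in(0,\theta]$ with $u_1$, on the side of $n$. Its contribution to the residue of $\Psi$ along the line is a negative multiple of $\cos\theta_j/\sin^3\theta_j>0$. These contributions cannot cancel, and $j=2$ occurs. This is a contradiction.
\end{proof}

\section{Technical preparations, II}\label{S4}

In this section $F_\lambda(V)=F_\lambda(Y)$. Charts, $\Sigma$ and openness refer to $V$. By Lemma \ref{dir}, the two potentials have the same gap vectors. For a gap vector $e$, put
\[
s(e)=\varepsilon_V(e)\varepsilon_Y(e).
\]

Assume $\tau\le|a|^5$. Then $\N$ consists of two balls at distance at least $|a|/2$, which are coupled by an operator of norm $O(\tau^{-\infty})$. Hence $g^\circ=O(\tau^{-\infty})$, the vector $\varphi^\circ$ is $O(\tau^{-\infty})$ on the ball about $a$, and $\psi^\circ$ is $O(\tau^{-\infty})$ on the ball about $0$. By Lemma \ref{geom}(2) and the formulas after \eqref{schur},
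\[
\frac{\partial(A^\circ,B^\circ)}{\partial(\alpha,\beta)}=\begin{pmatrix}n_0&0\\0&n_a\end{pmatrix}+o(1),\qquad n_0=\sum(\varphi_\xi^\circ)^2,\quad n_a=\sum(\psi^\circ_\xi)^2 .
\]

\begin{lemma}\label{compare}
Consider a $K$-chart with $\tau\le|a|^5$ on which \textup{(C1)} and \textup{(C2)} also hold for $Y$. Assume that $|n_0^Y|,|n_a^Y|\ge1/K$ on $\Sigma^\circ$. Then at the points $\Sigma(w)$, $w\in G$,
\[
|A_Y|+|B_Y|=o(1)|g_V|,\qquad g_Y^2=(\theta+o(1))\,g_V^2,\qquad\theta=\frac{n_0^Yn_a^Y}{n_0^Vn_a^V}.
\]
\end{lemma}
\begin{proof}
Fix $w\in G$. Divide $A,B,g$, for both potentials, by a small constant multiple of $\sigma$. Then $(x,y)=(A_V,B_V)$ are coordinates on a unit bidisc centered at $\Sigma(w)$. On this bidisc, $g_V$, $g_Y$ and their derivatives are $o(1)$. Moreover, with constants $a_0,b_0$ and with errors that are small together with their derivatives,
\[
A_Y=a_0+\frac{n_0^Y}{n_0^V}\,x+o(1),\qquad B_Y=b_0+\frac{n_a^Y}{n_a^V}\,y+o(1).
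\]
The functions $f_V=xy-g_V^2$ and $f_Y=A_YB_Y-g_Y^2$ have the same zeros. Choose $y\in\{\frac14,\frac12\}$ so that $B_Y$ is bounded away from zero. For this $y$, the function $f_V$ has a zero with $x=o(1)$. Hence $a_0=o(1)$, and similarly $b_0=o(1)$. Thus $f_Y=\theta xy+o(1)$.

The function $f_V$ has only one critical point, so it has no multiple factor. Therefore $q=f_Y/f_V$ is holomorphic. On the torus $|x|=|y|=\frac12$ we have $q=\theta+o(1)$, and the maximum principle extends this inside. At the origin, $f_V=-g_V^2$ and $\nabla f_V=o(1)g_V$. Differentiating $f_Y=qf_V$ there gives
\[
A_Y\nabla B_Y+B_Y\nabla A_Y=o(1)(|g_V|+|g_Y|).
\]
So $|A_Y|+|B_Y|=o(1)(|g_V|+|g_Y|)$. Substituting this into $A_YB_Y-g_Y^2=-qg_V^2$ proves both claims.
\end{proof}

On an open chart of this kind, $\chi=g_Y/g_V$ is therefore holomorphic along $\Sigma$, and $\chi^2=\theta+o(1)$. On the charts of Lemma \ref{omega} we have $\theta=1+O(1/M)$. So for each open $a$ there is a sign $S(a)=\pm1$ to which $\chi$ is close throughout the part of $\Omega_a$ where $\tau\le|a|^3$. This is the sign called $s(a)$ in the introduction. We next relate it for different vectors $a$.

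Fix $\ell=\R u\in\D(V)$ and a sequence $a=a_j\in\Lambda\setminus\ell$ with $|a_j|\to\infty$. We pass to subsequences freely. By \eqref{coord}, there is $w_j$ at which $k\cdot u=0$ for $\alpha=\beta=0$. It satisfies $\tau\le C|a|^2$, because $\dist(u,\R a)\ge c/|a|$. We call the region where $\alpha$, $\beta$ and $w-w_j$ are bounded a \emph{zone} for $\ell$.

By Lemma \ref{geom}(1),(2), in a zone the function $z=k\cdot u$ is almost affine in $w$, with slope of modulus $\frac12$, and $\partial_{\alpha,\beta}z=O(1/|a|)$. Put $E=z^2-\alpha$. For $\xi\in\ell$ we have $l_\xi=(z+u\cdot\xi)^2-E$. For the other points of the ball about $0$, Lemma \ref{geom}(3) gives $|l_\xi|\ge\tau^{1/2}$. So on this ball $H_\N$ reduces in the limit to $h(z)-E$.

For the ball about $a$ there are two possibilities.

\emph{Single zone: $|(k+a)\cdot\eta|\to\infty$ at $w_j$ for each nonzero $\eta\in\Lambda$.} By the proof of Lemma \ref{omega}, the zeros attached to the pivot $a$ converge to a discrete set $Z$ in the $z$-plane. Locally uniformly off $Z$, the minimum of $|l_\xi|$ over the points $\xi\ne a$ of this ball tends to infinity. Hence $B^\circ-\beta\to0$ and $n_a\to1$.

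\emph{Double zone: $(k+a)\cdot u'$ stays bounded for a unit vector $u'$ that spans a lattice line $\ell'$.} By \eqref{coord}, $k+a=R_ak+O(1/|a|)$. The real and imaginary parts of $k$ are almost orthogonal and have almost equal lengths $\asymp\tau$. So $u$ and $R_au'$ both lie within $O(1/\tau)$ of the line normal to these two parts. Orient $u'$ so that $R_au'-u=O(1/\tau)$. Then
\[
(k+a)\cdot u'=z+t+o(1),\qquad t=\lim k\cdot(R_au'-u).
\]
The \emph{offset} $t$ is constant in the zone, because $k$ varies there by $O(\tau/|a|)$. The vector $R_au'-u$ is almost orthogonal to the normal line, so $t=0$ only if $R_au'-u=o(1/\tau)$. On the ball about $a$, the operator reduces in the limit to the Hill operator of $\ell'$ at $z+t$.

We have $R_au'-u=u'-u-2(u'\cdot a)a/a^2$. The case $u'=-u$ would make $a\cdot u$ unbounded, whereas $k\cdot u$ and $(k+a)\cdot u$ are bounded. So in a double zone one of the following holds:
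\begin{equation}\label{alt}
\begin{aligned}
&\text{(i) } u'=u\text{ and }a\cdot u=O(1);\\
&\text{(ii) } \ell'\ne\ell\text{ and }\dist(a,\R(u'-u))=O(1),\text{ with }o(1)\text{ in place of }O(1)\text{ if }t=0.
\end{aligned}
\end{equation}

\begin{lemma}\label{move}
Let the vectors $a_j$ be open.
\begin{enumerate}
\item Suppose the zone is single, and let $e\in\ell$ be a gap vector. Then for large $j$ the vector $a_j-e$ is open, and $S(a_j-e)=S(a_j)s(e)$. The corresponding zone of $a_j-e$ is again single.
\item Suppose the zone is double with offset $t$. Let $\omega$ be a tip of $\ell$ such that $\omega+t$ is not a tip of $\ell'$. Then $a_j+2(\re\omega)u$ is open for large $j$. Its corresponding zone is double with offset $t+2\re\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: paths.} In case (1), orient $u$ so that $u\cdot e>0$, and put $z_*=-\frac12u\cdot e$. Take $0<x_1<p/2$ and a large $y_1$. Let $\gamma$ be the polygonal path through
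\[
z_*+x_1+iy_1,\qquad z_*+x_1,\qquad z_*-x_1,\qquad z_*-x_1+iy_1 .
\]
Continued along $\gamma$, the eigenvalue $E(z)$ stays simple. It passes through the lower edge of the gap at $z_*$ and ends as $E(z+u\cdot e)$.

In case (2), put $e=-2(\re\omega)u$. Let $\gamma$ descend from a large height along a vertical line that avoids all slits of both Hill operators, circle $\omega$ once closely, and return. Again $E(z)$ ends as $E(z+u\cdot e)$. The eigenvalue $E'(z+t)$ of the second Hill operator returns to itself.

After a small deformation we may assume the following. The path avoids $Z$, the continued eigenvalues are simple along it, and their eigenvectors have nonzero $0$th components for both $V$ and $Y$. For a symmetric operator with such an eigenvalue, the restriction to $\xi\ne0$ is invertible, and the scalar Schur complement has a simple zero.

By the limits described above, for large $j$ the path is therefore covered by a chain of overlapping $K$-charts, with $K$ independent of $j$. Their centers have $\alpha=z^2-E$, and $\beta=0$ or $\beta=(z+t)^2-E'$. They all satisfy the hypotheses of Lemma \ref{compare}.

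Since $y_1$ is large, the initial point lies in $\Omega_a$. Indeed, in the zone the discs removed in Lemma \ref{omega} either lie in horizontal strips of bounded height or shrink to points of $Z$. So all the charts of the chain are open. At the final point $l_e$ and $l_a$ are small, and for the same reason $k+e$ lies in a standard chart for $a-e$. Replacing $k$ by $k+e$ increases $z$ by $u\cdot e$ and leaves the momentum $k+a$ of the second pivot unchanged. This gives the assertions about the new zone.

\emph{Step 2: change of pivot.} At the final point, mark by a prime the objects \eqref{schur} for the pivots $\{e,a\}$. Pairing the primed and unprimed equations and using the symmetry of $H$, we get
\begin{equation}\label{pivot}
A'\varphi_e=A\varphi'_0,\qquad g'\varphi_e=g+A\psi'_0,\qquad B'=B+g\psi'_0-g'\psi_e .
\end{equation}
Here $\varphi_e$ has a finite nonzero limit, $\varphi_0'$ is bounded, and $\psi_e,\psi'_0=O(\tau^{-\infty})$.

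The truncated version of \eqref{pivot} shows that the two curves $\Sigma^\circ$ are $O(\tau^{-\infty})$-close. The function $z$ is an almost affine coordinate on both. So we can pick a point of $\Sigma$ at which $g_V\ne0$ and Lemma \ref{far} applies to both pairs of pivots. At this point,
\[
A'_V=0,\qquad g'_V=g_V/\varphi_e^V,\qquad B'_V=o(1)g_V .
\]
By Lemma \ref{compare}, also $g_Y'=(g_Y+o(1)g_V)/\varphi_e^Y$.

There is thus a point of $\Sigma'$ within $o(1)|g_V|$ of the chosen point, in the primed coordinates $\alpha,\beta$. The derivatives of $g'_V$ and $g'_Y$ are $O(\tau^{-\infty})$. At that point of $\Sigma'$ we therefore have $g'_V\neq0$ and
\begin{equation}\label{ratio}
\chi'=(1+o(1))\,\chi\,\varphi_e^V/\varphi^Y_e .
\end{equation}
In particular, $a-e$ is open. This proves (2) and the first claim of (1).

\emph{Step 3: the sign.} In case (1), let $\phi^V(z)$ be the Hill eigenvector, normalized by $\sum\phi_\xi^2=1$ and continued along $\gamma$ from $\phi_0\approx1$. Define $\phi^Y$ in the same way. In the limit, $\varphi=\phi/\phi_0$ and $\theta=(\phi^V_0/\phi_0^Y)^2$. By Lemma \ref{compare}, the quantity $\chi\phi_0^Y/\phi_0^V$ is $\pm1+o(1)$ along the chain. By continuity the sign is constant, so it equals $S(a)$. Then \eqref{ratio} gives
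\[
\chi'=(S(a)+o(1))\,\phi_e^V/\phi_e^Y\quad\text{at the final point}.
\]

Along the undeformed path, the map $(\phi_\xi)\mapsto(\overline{\phi_{e-\xi}})$ sends normalized eigenvectors at $z$ to normalized eigenvectors at $2z_*-\bar z$. This reflection exchanges the two halves of the path. At $z_*$ the eigenvector is real, and the map multiplies it by the parity $\varepsilon(e)$. Hence the final value of $\phi_e$ is $\varepsilon(e)$ times the conjugate of the initial value of $\phi_0$, so it is close to $\varepsilon(e)$. Thus $\chi'$ is close to $S(a)s(e)$. It is also close to $S(a-e)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S5}

Write $\D_0=\D_0(V)$, and let $L$ be its span. Join two lines of $\D_0$ if they are not orthogonal. The resulting graph is connected, since two components would span two mutually orthogonal planes in $\R^3$.

\begin{lemma}\label{escape}
Let $V$ be non-exceptional and let $\mathcal F\subset\D_0$ be finite and nonempty. Then there are open vectors $a_j$ and a unit vector $v$ such that
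\[
a_j/|a_j|\to v,\qquad\dist(a_j,\R v)\to\infty,\qquad|a_j\cdot u|\to\infty\ \text{ for each }\R u\in\mathcal F .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: open vectors.} There are open vectors $a_j\in L$ with $|a_j|\to\infty$ and $a_j/|a_j|\to v$ such that one of the following holds:
\begin{enumerate}
\item[(A)] $a_j\notin\R v$ for all $j$;
\item[(B)] $\R v\in\D_0$, and $R_v\ell\notin\D(V)$ for some $\ell\in\D_0$.
\end{enumerate}
If $\D_0$ is infinite, take gap vectors on distinct lines and apply Lemma \ref{source}(1). This gives (A).

Suppose $\D_0$ is finite and some line $\R v\in\D_0$ carries infinitely many gap vectors. Take these vectors. Since $V$ is not exceptional, $R_v\ell\notin\D_0$ for some $\ell\in\D_0$. The line $R_v\ell$ is neither parallel nor orthogonal to $v$, so it cannot be an isolated line either. This gives (B).

In the remaining case, Lemmas \ref{polygon} and \ref{source}(2) give (A).

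\emph{Step 2: leaving the line $\R v$.} Suppose that $\dist(a_j,\R v)$ is bounded. Choose $\ell=\R u\in\D_0$ that is neither parallel nor orthogonal to $v$; in case (B), take the line given there. Such a line exists. Otherwise $v\in L$ would force $\R v\in\D_0$, and this line would be isolated.

We claim that there is a vector $e\notin\R v$ such that, for each fixed $n\ge1$, the vector $a_j+ne$ is open for large $j$. If the zone for $\ell$ is single, this follows by iterating Lemma \ref{move}(1).

Suppose the zone is double. Since $u\cdot v\ne0$, alternative (ii) of \eqref{alt} holds. So $u'-u$ is parallel to $v$, that is, $u'=R_vu$. Order $\C$ lexicographically, first by imaginary part and then by real part. Let $\omega$ and $\omega'$ be the greatest tips of $\ell$ and $\ell'$. If $\ell'$ has no tips, regard $\omega'$ as $-\infty$. Note that $\re\omega>0$.

We cannot have both $t=0$ and $\omega=\omega'$. In case (B), the line $\ell'$ has no tips. In case (A), the line $\R v$ would contain the nonzero lattice vector $2(\re\omega)(u'-u)$. Then $\dist(a_j,\R v)\to0$ would force $a_j\in\R v$ for large $j$.

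By the symmetry between the pivots, assume $\omega\ge\omega'$. Choose the sign so that $\pm t\ge0$. Then $\omega\pm t>\omega'$. Since the set of tips is symmetric about $0$, the point $\pm\omega+t$ is not a tip of $\ell'$. Lemma \ref{move}(2) applies to the tip $\pm\omega$ and increases $\pm t$. It can therefore be repeated indefinitely, and the claim follows.

Now replace $a_j$ by $a_j+n_je$, where $n_j\to\infty$ slowly enough. The new vectors are open and have the same limiting direction, and $\dist(a_j,\R v)\to\infty$.

\emph{Step 3: leaving the planes $u^\perp$.} Enlarge $\mathcal F$ to a finite connected subgraph that contains a line not orthogonal to $v$. Call $\R u\in\mathcal F$ \emph{available} if $|a_j\cdot u|\to\infty$. At least one line is available. By \eqref{alt} and Step 2, every zone for an available line is single.

Suppose a line $\R u_1\in\mathcal F$ is not available but is joined to an available line $\ell$. Pass to a subsequence on which $a_j\cdot u_1$ is bounded, and let $e\in\ell$ be a gap vector. By Lemma \ref{move}(1), we may replace $a_j$ by $a_j+n_je$ with $n_j\to\infty$ slowly. This preserves all the properties obtained so far and makes $\R u_1$ available. After finitely many steps every line of $\mathcal F$ is available.
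\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Assume $F_\lambda(V)=F_\lambda(Y)$. Lemma \ref{dir} gives (1) and (3). For (2), we may assume $\D_0\ne\emptyset$.

Let $e_1,\dots,e_n$ be gap vectors on lines of $\D_0$ with $e_1+\dots+e_n=0$. Apply Lemma \ref{escape} to these lines. The three limits in that lemma persist when $a_j$ is changed by a fixed vector. So by \eqref{alt}, all zones of the shifted sequences for these lines are single. Applying Lemma \ref{move}(1) $n$ times gives
\[
S(a_j)=S(a_j-e_1-\dots-e_n)=S(a_j)\,s(e_1)\cdots s(e_n).
\]
Hence $s(e_1)\cdots s(e_n)=1$. It follows that $s$ extends to a homomorphism $\Lambda_0\to\{\pm1\}$, where $\Lambda_0$ is the lattice generated by the gap vectors on the lines of $\D_0$. Choose $x_0$ with $e^{i\xi\cdot x_0}=s(\xi)$ for all $\xi\in\Lambda_0$.

Let $\ell\in\D_0$. By (H3), $x_0$ is a half-period of $V_\ell$. So $V_\ell(\cdot+x_0)$ is even, and its parities are $s(e)\varepsilon_V(e)=\varepsilon_Y(e)$. It has the same gaps as $Y_\ell$. By (H4), $Y_\ell=V_\ell(\cdot+x_0)$. Summing over $\ell\in\D_0$ gives (2).

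Conversely, assume (1)--(3), and let $k$ be real. Decompose $\Lambda$ into cosets of the orthogonal sum of $\Lambda\cap L$ and the groups $\Lambda\cap\ell$ with $\ell$ isolated. On each coset the variables separate, and the corresponding factors for $V$ and $Y$ are unitarily equivalent. So $V$ and $Y$ are Floquet isospectral.

For $t>0$, the trace $\sum_me^{-t\lambda_m(k)}$ over the eigenvalues of \eqref{bloch} is entire in $k$. It is therefore the same for $V$ and $Y$ at every complex $k$. Only finitely many eigenvalues lie in each left half-plane, so these traces determine the eigenvalues. Thus $F_\lambda(V)=F_\lambda(Y)$ for every $\lambda$.
\end{proof}

\section{Proof of Theorems \ref{main2} and \ref{main3} and Corollary \ref{cor}}\label{S6}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
Here $\D_0(V)=\D(V)$ is infinite. So $V$ is not exceptional and $V=[V]+V_0$. Apply Theorem \ref{main}.
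\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main3}]
The set $\D(V)$ has at least two lines, and no two of them are orthogonal. So $\D_0(V)=\D(V)$.

Suppose this set is invariant under $R_b$, where $b\in\Lambda$ spans one of its lines. Let $b'\in\Lambda$ span another. Then $R_bb'=b'-2(b\cdot b')b/b^2$ is parallel to a lattice vector, which forces $(b\cdot b')/b^2$ to be rational. A nonzero multiple of $b'-(b\cdot b')b/b^2$ then lies in $\Lambda$ and is orthogonal to $b$, contrary to the hypothesis. Hence $V$ is not exceptional, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
Conditions (1)--(3) of Theorem \ref{main} hold. The last two paragraphs of the proof of that theorem give both conclusions.
\end{proof}

\end{document}
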